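\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Gr}{\operatorname{Gr}}

\begin{document}

\title[The $K(\pi,1)$ conjecture for mixed elliptic motives]
{Failure of the $K(\pi,1)$ conjecture\\ for mixed elliptic motives}
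\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction and conventions}

\subsection{Introduction}
Bloch and Kriz \cite{BK} obtained an abelian category of mixed Tate motives
from the $0$-th cohomology of the bar complex of a cycle algebra.
By Terasoma's theorem \cite{T}, the whole bar complex governs the corresponding
DG category. The abelian category can therefore be expected to compute motivic
cohomology when the bar complex has no cohomology outside degree $0$.
This is the $K(\pi,1)$ property. Its negative half is a vanishing statement of
Beilinson--Soul\'e type. Its positive half implies that higher extensions are
built from $1$-extensions inside the category.

The next case after Tate motives is the category generated by the motive $M$ of
an elliptic curve $E$. It was studied by Goncharov \cite{Go} and Bloch \cite{Bl},
and the bar construction was extended to it by Patashnick \cite{Pa},
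Kimura--Terasoma \cite{KT} and Cao \cite{Ca}. The expectation that its $\Ext$
groups are the motivic cohomology groups appears in \cite{Pa} as the conjecture
of agreement with motivic cohomology. We call it the $K(\pi,1)$ conjecture
for $E$.

In this paper we prove that this conjecture is false for every elliptic curve
over $\C$. The group
$$
\Hom(\Q,\Sym^4M(-1)[2])\subset CH^3(E^4)
$$
has infinite dimension modulo products of $1$-extensions, and the bar complex has
infinite dimensional cohomology in every positive degree
(Corollary \ref{cor}). Adding finitely many abelian varieties to the category
does not remove these classes (Theorem \ref{main}). The proofs assume no
conjecture. They leave open the conjecture for Tate motives, and they say nothing
about $\Sym^nM(m)$ with $m\geq 0$.

The mechanism is the following. Suppose that $E$ is defined over $k$, and consider
a class over the function field of a curve $X/k$. It has an Abel--Jacobi
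invariant with coefficients in $H^1(X)\otimes\Sym^4M(-1)$. In a product of two
$1$-extensions, one factor has Hodge level at least $3$, and the realization of
such an extension cannot vary along $X$. Hence the invariant of a product involves
only the part of $H^1(X)$ which comes from $E$. The main work is to find cycles
on $X\times E^4$ with nonzero invariant for curves $X$ unrelated to $E$.
We obtain them from two elliptic K3 surfaces with the same fibers (Section
\ref{sec cycle}). A period of this cycle vanishes to second order along a
divisor where $X$ becomes singular, which shows that the cycle is generically
nontrivial (Section \ref{sec period}). A $p$-adic argument then carries the
nontriviality to the isogeny class of any given $E$ (Section \ref{sec padic}).

Several ingredients have precedents. The use of the Hodge level to force rigidity
is due to Griffiths \cite{Gr}. Cycles over function fields of curves are detected
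by Abel--Jacobi invariants in \cite{GGP}. Our cycle is an analogue of the
diagonal cycle of Gross and Schoen \cite{GS}. The closest nonvanishing results
known to us concern cycles on $E^3$, see \cite{BST} and \cite{SS}. Isogenies are
used to produce independent cycles in \cite{No} and \cite{SS}. The comparison of
$p$-adic and complex horizontal sections follows Lawrence and Venkatesh \cite{LV}.

\subsection{Conventions}
\label{conventions}
Chow groups and motives have rational coefficients, and $DM(F)$ is Voevodsky's
category over $F$. The group $\{\pm1\}^4\rtimes S_4$ acts on $E^4$. We write $\Pi$
for the projector of the character which is $-1$ on each of the four inversions
and on each transposition. Then $\Pi H^{\bullet}(E^4)=\Sym^4H^1(E)$, and this
summand contains $H^{4,0}$ and $H^{0,4}$.

Let $k$ be finitely generated over $\Q$. A \emph{Galois module} is a
$\Q_p$-representation of an open subgroup of $\Gal(\bar k/k)$, which may be shrunk
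at will. We put $H^1_{\Gal}(W)=\varinjlim H^1(k',W)$, where $k'$ runs over finite
extensions of $k$. The transition maps are injective. In this context $H^i(Y)$
means $H^i(Y_{\bar k},\Q_p)$. By Faltings \cite{F1}, the cohomology of an abelian
variety is semisimple, and the $H^1$ of two non-isogenous elliptic curves have no
common constituent.

Fix an embedding $\bar k\to\overline{\Q}_p$. The \emph{Hodge degrees} of a de Rham
Galois module $W$ are the integers $i$ with $\Gr^iD_{dR}(W)\neq0$. Thus $H^1$ of an
elliptic curve has Hodge degrees $0,1$, and $\Q_p(1)$ has Hodge degree $-1$.

\section{Elliptic cycle algebra and bar complex}

\subsection{Definition of decomposable cycles}

\begin{definition}
Let $E$ be an elliptic curve and $P$ an abelian variety over an algebraically
closed field $F$ of characteristic zero. We denote by $D_P\subset CH^3(E^4)$ the
subspace spanned by the classes $\beta_*\alpha$ of codimension $3$, where $a\geq0$
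and
$$
\alpha\in CH^i(P^a),\qquad \beta\in CH^j(P^a\times E^4)
$$
are both homologically trivial.
\end{definition}

\begin{theorem}[Main Theorem]
\label{main}
Suppose that $E$ and $P$ are defined over a subfield of $F$ over which $F$ is not
algebraic. Then the image of $\Pi CH^3(E^4)$ in $CH^3(E^4)/D_P$ has infinite
dimension. In particular this holds for all $E$ and $P$ over $F=\C$.
\end{theorem}

The proof is completed in Section \ref{sec proof}. We first draw the consequences
for mixed elliptic motives.

\subsection{Cohomology of the bar complex}
Let $G$ be the Mumford--Tate group of $E$, which is $GL_2$ if $E$ has no complex
multiplication. There is a tensor functor $W\mapsto W(M)$ from representations of
$G$ to $DM(F)$ which sends the standard representation, of weight $-1$, to
$M=h_1(E)[-1]$ (see \cite{Ca}). If $W$ is irreducible of weight $-w$, then
$W(M)[w]$ is a direct summand of a twist of the Chow motive of a power of $E$.
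In particular
\begin{gather}
\Hom(\Q,W(M)[i])=0\quad\text{for }i>w,\label{chow bound}\\
\Hom(\Q,\Sym^4M(-1)[2])=\Pi CH^3(E^4).\nonumber
\end{gather}

The choice of a model will play no role, so we use only the following properties.

\begin{definition}
An \emph{elliptic cycle algebra} is an augmented DGA $A$ in the category of
ind-representations of $G$, with natural isomorphisms
$$
H^i((A\otimes W)^G)\simeq\Hom_{DM(F)}(\Q,W(M)[i])
$$
compatible with products. Its reduced bar complex is denoted by $B(A)$.
\end{definition}

\begin{corollary}
\label{cor}
Let $E$ be an elliptic curve over an algebraically closed field $F$ of
characteristic zero which is not algebraic over $\Q(j(E))$.
\begin{enumerate}
\item For every elliptic cycle algebra $A$, the space $H^1(B(A))$ has infinite
dimension. If $A$ is graded commutative, so has $H^i(B(A))$ for every $i\geq1$.
\item Let $\mathcal M$ be a $\Q$-linear abelian category with an exact finite weight
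filtration, whose pure objects are the pure representations of $G$. Suppose given
linear maps
$$
\Ext^i_{\mathcal M}(W,W')\to\Hom_{DM(F)}(W(M),W'(M)[i])
$$
compatible with composition. For $W=\Q$, $W'(M)=\Sym^4M(-1)$ and $i=2$, the cokernel
has infinite dimension.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $W$ be nontrivial and irreducible of weight $-w$. A morphism $\Q\to W(M)[w]$ is
homologically trivial. For $w\neq0$ this holds for degree reasons, and for $w=0$ it
holds because $W$ contains no Hodge class.

(1) Let $A(w)$ be the part of $A$ which pairs with representations of weight $-w$,
and put $C=\bigoplus_wH^w(A(w))$. By (\ref{chow bound}) there are maps of augmented
DGA's
$$
A\xleftarrow{\ \sim\ }\bigoplus_w\tau_{\leq w}A(w)\longrightarrow C,
$$
the first being a quasi-isomorphism. The augmentation ideal $C^+$ is the sum of the
nontrivial isotypic components. We obtain a map
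$H^1(B(A))\to C^+/(C^+\cdot C^+)$, which sends the bar cocycle $[x]$ of a closed
element $x\in A(2)$ of degree $2$ to the class of $x$. By the first paragraph, the
part of $\Pi CH^3(E^4)$ coming from $C^+\cdot C^+$ lies in $D_E$. Theorem
\ref{main} therefore gives infinitely many independent classes $[x_n]\in H^1(B(A))$.

If $A$ is graded commutative, $H^{\bullet}(B(A))$ is a graded commutative Hopf
algebra in which the $[x_n]$ are odd and primitive. The iterated reduced coproduct
of a product of $i$ of them is their antisymmetrized tensor product. Hence they
generate an exterior algebra.

(2) Write a class in $\Ext^2_{\mathcal M}(\Q,W')$ as $\beta\circ\alpha$ with
$\alpha\in\Ext^1(\Q,N)$ and $\beta\in\Ext^1(N,W')$. Denote the weight filtration by
$N_{\leq w}$. Pure objects are semisimple, so
$\Ext^1(\Q,N/N_{\leq-1})=0$ and $\Ext^1(N_{\leq-2},W')=0$. We may thus replace $N$ by
$N_{\leq-1}/N_{\leq-2}$. Then the image of $\beta\circ\alpha$ lies in $D_E$.
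\end{proof}

\begin{remark}
This is the first motive of weight $-2$ for which such a failure is possible.
Indeed $\Hom(\Q,\Q(1)[2])=0$, and $\Hom(\Q,\Sym^2M[2])$ consists of zero-cycles on
$E^2$ and is spanned by products of points. Some hypothesis on $F$ should also be
necessary, since Beilinson's conjectures predict $\Pi CH^3(E^4)=0$ for
$F=\overline{\Q}$.
\end{remark}

\section{Cycles on products of Inose surfaces}
\label{sec cycle}

\subsection{Definition of Inose surfaces}
For $u\neq\pm1$ let $E_u$ be the elliptic curve $y^2=x^3-3x+2u$. Its $j$-invariant is
$1728/(1-u^2)$. For a pair $(u_1,u_2)$ put
$$
\sigma(\lambda)=u_1u_2+\frac12\Bigl((1-u_1^2)\lambda+\frac{1-u_2^2}{\lambda}\Bigr).
$$
This is a double cover of the projective line with critical values
$$
s_{\pm}=u_1u_2\pm r,\qquad r^2=(1-u_1^2)(1-u_2^2).
$$
If $u_i=\cos\theta_i$, these are $\cos(\theta_1\mp\theta_2)$. Let $S$ be the minimal
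elliptic surface over the $\lambda$-line with fibers $E_{\sigma(\lambda)}$.

\begin{proposition}[Inose]
The surface $S$ is a K3 surface. Over an algebraically closed field of
characteristic zero there is a dominant rational map
$E_{u_1}\times E_{u_2}\dashrightarrow S$.
\end{proposition}

\begin{proof}
For curves $y^2=x^3+ax+b$ and $y^2=x^3+cx+d$ with discriminants $\Delta_1,\Delta_2$,
the equation
$$
Y^2=X^3-3acX+\tfrac1{64}(\Delta_1t^n+864bd+\Delta_2t^{-n})
$$
defines a K3 surface for $n=1$, and the Kummer surface of their product for $n=2$
\cite[\S2.1]{KK}. The second dominates the first by $t\mapsto t^2$. For $n=1$,
$a=c=-3$, $b=2u_1$, $d=2u_2$ and $(X,Y,t)=(3x,\sqrt{27}\,y,\lambda)$, it is the
equation of $S$.
\end{proof}

We spread this out from the geometric generic point. We get a smooth, geometrically
irreducible affine surface $T$ over a number field, with functions $u_1,u_2,r$, such
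that
\begin{enumerate}
\item $u_i$, $1-u_i^2$ and $1-s_+^2$ are invertible, and
$(j(E_{u_1}),j(E_{u_2})):T\to\mathbf A^2$ is \'etale,
\item the surfaces $S$ form a smooth projective family over $T$, and the graphs
$\Gamma\subset E_{u_1}\times E_{u_2}\times S$ of the rational maps form a flat family.
\end{enumerate}

\subsection{Definition of the cycle}
Let $b\in T\times T$. The objects of the second factor are written
$u_3,u_4,\sigma',s'_\pm,S',\Gamma'$, and we put $j_i=j(E_{u_i})$. Assume that
$\{s_\pm\}$ and $\{s'_\pm\}$ are disjoint. Then
$$
X=\{(\lambda,\lambda')\in\mathbf P^1\times\mathbf P^1\mid
\sigma(\lambda)=\sigma'(\lambda')\}
$$
is a double cover of the $\lambda'$-line with four branch points. It is an elliptic
curve with origin $(0,0)$. Let $\iota$ be the covering involution.

\begin{definition}
Put $Y=X\times S\times S'$. For $x=(\lambda,\lambda')\in X$ general, the fiber of $S$
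over $\lambda$ and the fiber of $S'$ over $\lambda'$ are the same curve
$E_{\sigma(\lambda)}$. Let $Z_0\subset Y$ be the closure of the surface of all
$(x,q,q)$ with $q\in E_{\sigma(\lambda)}$. We define
$$
Z=Z_0-(\iota\times1\times1)_*Z_0 .
$$
\end{definition}

The variety $S\times S'$ has no odd cohomology, so $\iota$ acts trivially on $H^6(Y)$.
Thus the two components of $Z$ have the same nonzero class. They are distinct, and
the localization sequence gives
\begin{equation}
\label{extension}
0\to H^5(Y)(3)\to H^5(Y-|Z|)(3)\to\mathbf 1\to0,
\qquad H^5(Y)=H^1(X)\otimes H^4(S\times S').
\end{equation}
In Hodge theory and in \'etale cohomology, this extension represents the
Abel--Jacobi class of $Z$ up to sign \cite[\S9]{J2}.

Choose a dense affine open set $U\subset T\times T$ over which $X$ is smooth and
$Y-|Z|$ is the complement of a relative normal crossing divisor in a smooth
projective family. After shrinking $U$, the de Rham version of (\ref{extension}) is
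an exact sequence of filtered vector bundles with connection. Let $\mathcal H$ be its
middle term, and fix a section $e_F$ of $F^0\mathcal H$ lifting $1$. We denote by
$$
\rho:H^5_{dR}(Y)\to H^1_{dR}(X)\otimes H^4(S\times S',\mathcal O)
$$
the natural projection. The last factor is a line.

\section{Period along a vanishing cycle}
\label{sec period}

\begin{proposition}
\label{generic}
There is no horizontal lift $e$ of $1$ to $\mathcal H$, on a nonempty open subset of
$U(\C)$, such that $\rho(e-e_F)=0$.
\end{proposition}

Locally on $(T\times T)(\C)$ write $E_{u_i}=\C/(\Z+\Z\tau_i)$ with coordinate $z_i$.
The $\tau_i$ are local coordinates on $T\times T$. The forms
$$
\omega=\Gamma_*(dz_1\wedge dz_2),\qquad\omega'=\Gamma'_*(dz_3\wedge dz_4)
$$
are nonzero holomorphic $2$-forms on $S$ and $S'$, so they vanish nowhere. A polynomial
is called \emph{multi-affine} if it has degree at most one in each variable. By the
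projection formula, the pairing of $\omega\wedge\omega'$ with a horizontal class of
$H^4(S\times S',\C)$ is a multi-affine polynomial in $\tau_1,\dots,\tau_4$.

\subsection{Local computation}
Fix a point $b_*$ on the diagonal of $(T\times T)(\C)$, and let $b$ vary in a small
ball around $b_*$. For $\sigma$ near $s_+(b_*)$ write
$E_\sigma=\C/(\Z+\Z\tau(\sigma))$ with coordinate $z$. We take $b_*$ general, so that
$\tau$ is a local coordinate on the $\sigma$-line.

The critical points of $\sigma$ and $\sigma'$ over $s_+$ and $s'_+$ are nondegenerate.
Near them there are coordinates $w,w'$, holomorphic in $b$, with
$$
\tau:=\tau(\sigma(\lambda))=\tau(s_+)+w^2,\qquad
\tau':=\tau(\sigma'(\lambda'))=\tau(s'_+)+w'^2 .
$$
Put $\epsilon=\tau(s'_+)-\tau(s_+)$. This function of $b$ vanishes at $b_*$ but not
identically. The local equation of $X$ is $w^2-w'^2=\epsilon$. Consider the disc
$$
\Delta:\quad w=\sqrt\epsilon\,t\cos\theta,\quad w'=i\sqrt\epsilon\,t\sin\theta
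\qquad(0\leq t\leq1).
$$
Its boundary $\gamma$ is a vanishing cycle of $X$. The involution $\iota$ is
$w\mapsto-w$, so it reverses $\gamma$. Define a $4$-chain $\Xi$ in $S\times S'$ by
$$
\Delta\times(\R/\Z)^2\ni(w,w',v_1,v_2)\mapsto
\bigl((w,\ z=v_1+v_2\tau),\ (w',\ z'=v_1+v_2\tau')\bigr).
$$
On $\gamma$ we have $\tau=\tau'$. Hence $\partial\Xi$ is the projection to $S\times S'$ of
the part of $Z_0$ over $\gamma$, and the part of $Z$ over $\gamma$ projects to
$2\partial\Xi$.

\begin{lemma}
\label{local}
The function $J(b)=\int_\Xi\omega\wedge\omega'$ is holomorphic near $b_*$, and it is not
a multi-affine polynomial in $\tau_1,\dots,\tau_4$.
\end{lemma}

\begin{proof}
Write $\omega=g(w)\,dw\wedge dz$ and $\omega'=h(w')\,dw'\wedge dz'$. The functions $g,h$ are
holomorphic, also in $b$, and have no zeros. The pullback of $\omega\wedge\omega'$ is
$$
\pm g(w)h(w')(\tau'-\tau)\,dw\wedge dw'\wedge dv_1\wedge dv_2 .
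$$
On $\Delta$ we have $\tau'-\tau=\epsilon(1-t^2)$ and
$dw\wedge dw'=i\epsilon t\,dt\wedge d\theta$. Therefore
$$
J=\pm i\epsilon^2\int_0^1\!\!\int_0^{2\pi}g(w)h(w')(1-t^2)t\,d\theta\,dt
=\pm\frac{\pi i}{2}\,\epsilon^2\bigl(g(0)h(0)+O(\epsilon)\bigr).
$$
Odd powers of $\sqrt\epsilon$ disappear in the integration over $\theta$, so $J$ is
$\epsilon^2$ times a holomorphic unit. Thus $J\neq0$, while $J$ and $dJ$ vanish on the
hypersurface $\epsilon=0$. A nonzero multi-affine polynomial has no repeated factor.
The locus where it vanishes together with its differential therefore has codimension
at least two.
\end{proof}

\subsection{Proof of Proposition \ref{generic}}
Suppose that $e$ exists. Since $U(\C)$ is connected, analytic continuation gives such
an $e$ on a small ball $\Omega\subset U(\C)$ inside the ball around $b_*$. Let $e_B$ be a
horizontal lift of $1$ over $\Omega$ which is rational in Betti cohomology. Let
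$\eta\in H^1(X,\Q)$ be Poincar\'e dual to $\gamma$. We put
$$
I(b)=\langle e_B-e_F,\ \eta\otimes(\omega\wedge\omega')\rangle ,
$$
omitting the factor $(2\pi i)^3$. By hypothesis $e_F$ may be replaced here by $e$.
Since $e_B-e$ and $\eta$ are horizontal, $I$ is a multi-affine polynomial.

On the other hand, represent $\eta$ by $\chi(s)\,ds$, where $s$ is the transverse
coordinate of a collar of $\gamma$ and $\chi$ is a bump function of integral one. The
closed form $\eta\wedge\omega\wedge\omega'$ lies in $F^4\subset F^3$. By Griffiths'
description of the Abel--Jacobi map,
$$
I(b)=\pm\int_D\eta\wedge\omega\wedge\omega'
=\pm\int\chi(s)\Bigl(\int_{D_s}\omega\wedge\omega'\Bigr)ds .
$$
Here $D$ is a rational $5$-chain with $\partial D=Z$, and $D_s$ is its slice over the
circle of coordinate $s$. The form $\omega\wedge\omega'$ vanishes on the complex surface
$|Z|$, so by Stokes' theorem the inner integral does not depend on $s$. After adding
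a chain supported in the image of $|Z|$, the projection of $D_s$ to $S\times S'$ has
the same boundary as $\pm2\Xi$. Hence $I(b)\mp2J(b)$ is a period of
$\omega\wedge\omega'$ over a rational cycle.

These periods are the values at $b$ of countably many multi-affine polynomials. By
Baire's theorem, one of them equals $I\mp2J$ on an open set. Then $J$ is multi-affine,
which contradicts Lemma \ref{local}. \qed

\section{Specialization to an isogeny class}
\label{sec padic}

Let $E$ be an elliptic curve over a finitely generated field $k$ of characteristic
zero. Given an embedding $\bar k\to\overline{\Q}_p$, the Galois module $V=H^4(E^4)(3)$
has weight $-2$ and Hodge degrees $-3,\dots,1$.

\begin{definition}
\label{V0}
Let $V_0$ be the quotient of $V$ by the sum of all submodules whose Hodge degrees lie
in $[-2,0]$.
\end{definition}

By semisimplicity, a module with Hodge degrees in $[-2,0]$ has no nonzero map to $V_0$.
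The map $V\to V_0$ kills $(1-\Pi)V$, and it is an isomorphism on the line
$\Gr^{-3}D_{dR}$. If $X$ is a smooth projective curve over $\bar k$ and
$z\in CH^3(X\times E^4)$ is homologically trivial, we denote by
$$
c(z)\in H^1_{\Gal}(H^1(X)\otimes V_0)
$$
the projection of its $p$-adic Abel--Jacobi class. This section is devoted to the
following theorem.

\begin{theorem}
\label{cycles}
For a suitable prime $p$ and embedding $\bar k\to\overline{\Q}_p$, there are pairwise
non-isogenous elliptic curves $X_1,X_2,\dots$ over $\bar k$ and homologically trivial
cycles $z_n\in\Pi CH^3(X_n\times E^4)$ with $c(z_n)\neq0$.
\end{theorem}

\subsection{Isogenous points in a residue disc}
We enlarge $k$ so that $U$ is defined over $k$. Let $\Lambda\subset U(\bar k)$ be the set
of points at which all four curves $E_{u_i}$ are isogenous to $E$. It is nonempty,
because an isogeny class is infinite and $(j_1,\dots,j_4):U\to\mathbf A^4$ is \'etale.
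For $b\in\Lambda$ we pull $Z$ back by $\Gamma$ and $\Gamma'$, then by isogenies
$E\to E_{u_i}$, and apply $\Pi$. This gives a homologically trivial cycle
$z_b\in\Pi CH^3(X_b\times E^4)$.

Enlarging $k$ again, fix $b_0\in\Lambda\cap U(k)$. Spread out $b_0$ and all the data of
Section \ref{sec cycle} over a smooth $\Z$-algebra $R$ with fraction field $k$. Choose a
closed point of $\operatorname{Spec}R$, with residue field $\F_q$ of large characteristic
$p$, at which the reduction of $E$ has a larger geometric endomorphism algebra than $E$.
This is automatic if $E$ has no complex multiplication. Otherwise take $p$ inert in the
CM field.

Lift \'etale coordinates at this point to algebraically independent Witt vectors. This
gives an embedding $R\subset W(\F_q)$, which we extend to $\bar k\to\overline{\Q}_p$. Put
$K=W(\F_q)[1/p]$. The coordinates $j_i$ identify the residue disc
$\mathcal D\subset U(W(\overline{\F}_p))$ of $b_0$ with the product of the discs
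$\mathcal D_i=j_i(b_0)+pW(\overline{\F}_p)$.

\begin{lemma}
\label{dense}
The set $\Sigma_i\subset\mathcal D_i$ of $j$-invariants of curves isogenous to $E$ is
infinite.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the curve $E_{u_i(b_0)}$ over $W(\overline{\F}_p)$ and
$\overline{\mathcal E}$ its reduction. Let $L\subset\End(\overline{\mathcal E})\otimes\Q$ be
the geometric endomorphism algebra of the generic fiber. Choose
$\vartheta\in\End(\overline{\mathcal E})$ outside $L$, so that $\Q(\vartheta)\cap L=\Q$.

The endomorphism $\alpha_n=1+np\vartheta$ has degree prime to $p$. Its kernel lifts to a
finite \'etale subgroup $C_n\subset\mathcal E$, and $j(\mathcal E/C_n)\in\Sigma_i$. If
$j(\mathcal E/C_m)=j(\mathcal E/C_n)$, then reducing an isomorphism between these curves
gives $\alpha_m\in\zeta\alpha_nL$ for some $\zeta\in\Aut(\overline{\mathcal E})$. For fixed
$\zeta$ and $n$ there is at most one such $m$, since $\alpha_m^{-1}\alpha_{m'}$ lies in
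$\Q(\vartheta)-\Q$ for $m\neq m'$. So each value of $j(\mathcal E/C_n)$ occurs finitely
often.
\end{proof}

The points of $\Sigma=\Sigma_1\times\dots\times\Sigma_4\subset\mathcal D$ belong to
$\Lambda$, and each is defined over a finite extension of $K$. By Strassmann's theorem,
applied in one variable at a time, a convergent power series on $\mathcal D$ which
vanishes on $\Sigma$ is zero.

\subsection{The Frobenius splitting}
We use the following standard facts on the complement of a relative normal crossing
divisor in a smooth proper scheme over $W(\F_{q^m})$. Its $p$-adic cohomology is
crystalline. The associated filtered module is, functorially, de Rham cohomology with
the Frobenius of log crystalline cohomology \cite[\S5]{F2}. Log crystalline cohomology
depends only on the special fiber, and in a family the resulting identification of the
fibers over a residue disc is the parallel transport of the Gauss--Manin connection
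(\cite[\S6]{Ka}, compare \cite[\S3]{LV}).

The $K$-linear Frobenius on $H^5_{dR}(Y_{b_0})(3)$ is pure of weight $-1$. So there is a
unique Frobenius invariant lift $e(b_0)\in\mathcal H_{b_0}\otimes K$ of $1$. It extends to
a formal horizontal section $e$ over $K$, which converges on $\mathcal D$ because $p$ is
odd. Put
$$
f=\rho(e-e_F).
$$
In a local frame, $f$ is a pair of power series over $K$ converging on $\mathcal D$.

\begin{lemma}
\label{f}
\begin{enumerate}
\item The series $f$ is not zero.
\item If $b\in\Sigma$ and $f(b)\neq0$, then $c(z_b)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose an embedding of fields $K\to\C$. The formal horizontal section $e$ becomes the
Taylor series of a holomorphic horizontal section near $b_0$. So $f\neq0$ by Proposition
\ref{generic}.

(2) The correspondences defining $z_b$ give a map $\pi:H^4(S\times S')(3)\to V_0$. It is an
isomorphism on $\Gr^{-3}D_{dR}$, because a dominant rational map is injective on
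$H^2(\mathcal O)$. Up to sign, $c(z_b)$ is the class of the pushout of (\ref{extension})
by $1\otimes\pi$.

Suppose $c(z_b)=0$. Over a finite extension of $K$, the filtered Frobenius module of the
pushout then contains a lift of $1$ which is Frobenius invariant and lies in $F^0$. By
purity, a lift fixed by a power of the linear Frobenius is unique, so it is the image of
$e(b)$. Therefore
$$
(1\otimes\pi)(e(b)-e_F(b))\in F^0\bigl(H^1_{dR}(X_b)\otimes D_{dR}(V_0)\bigr)
\subset H^1_{dR}(X_b)\otimes F^{-1}D_{dR}(V_0).
$$
Its image in $H^1_{dR}(X_b)\otimes\Gr^{-3}D_{dR}(V_0)$ is zero. This image is $f(b)$.
\end{proof}

\subsection{Proof of Theorem \ref{cycles}}
The curve $X_b$ is isogenous to the double cover of the $\sigma$-line branched at the
roots of
$$
(\sigma^2-2u_1u_2\sigma+u_1^2+u_2^2-1)(\sigma^2-2u_3u_4\sigma+u_3^2+u_4^2-1).
$$
Let $j'(u_1,\dots,u_4)$ be the $j$-invariant of this double cover. Write $u_i=\cos\theta_i$
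over $\C$. For general $(u_1,u_2,u_3)$ and $\theta_4=\theta_1+\theta_2-\theta_3$, we have
$u_4\neq\pm1$, and exactly two of the four roots coincide. Hence for $(j_1,j_2,j_3)$
outside a proper closed subset of $\mathbf A^3$ the following holds:
\begin{equation}
\label{pole}
\text{as a function of $u_4$, $j'$ has a pole at a point where $j_4$ is finite.}
\end{equation}

By Lemmas \ref{dense} and \ref{f}, we can choose
$(j_1,j_2,j_3)\in\Sigma_1\times\Sigma_2\times\Sigma_3$ satisfying (\ref{pole}) such that
$f(j_1,j_2,j_3,\cdot)$ is not zero. Inside $\mathcal D$ this choice fixes $u_1,u_2,u_3$.
Then $c(z_b)\neq0$ for all but finitely many $j_4\in\Sigma_4$.

It remains to see that these $X_b$ lie in infinitely many isogeny classes. We use the
Andr\'e--Pink theorem for curves (\cite[Theorem 1.2]{Or}, extending \cite{HP}): an
irreducible curve in $\mathbf A^2$ which contains infinitely many points of a product of
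two isogeny classes is horizontal, vertical, or a modular correspondence. By
(\ref{pole}), the curve $u_4\mapsto(j_4,j')$ is none of these, since modular polynomials
are monic in each variable. So each isogeny class contains $X_b$ for only finitely many
$j_4\in\Sigma_4$. \qed

\section{Indecomposability}
\label{sec proof}

\subsection{The invariant of a decomposable cycle}
Let $E$ and $P$ be defined over a finitely generated field $k$, and fix
$\bar k\to\overline{\Q}_p$. Let $\mathcal T$ be the Tannakian category of Galois modules
generated by $H^1(P\times E)$. It is semisimple.

Let $C$ be a smooth, geometrically connected affine curve over a finite extension $k'$ of
$k$, and $\overline C$ its smooth compactification. We take $k'$ large enough for all
modules and decompositions below to be defined. We write $H^i(C,W)$ for the continuous
\'etale cohomology of $C$ over $k'$ \cite{J1}, and keep $H^1(C)$ for geometric cohomology.
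Since $H^2(C)=0$, the Hochschild--Serre spectral sequence gives a map
$$
\delta:H^2(C,V)\to H^2(C,V_0)\to H^1_{\Gal}(H^1(C)\otimes V_0).
$$

For a constant abelian scheme over $C$ the Leray spectral sequence degenerates, as one
sees from the action of multiplication by integers. Let $L^{\bullet}$ be the Leray
filtration. If the class of $z\in CH^3(C\times E^4)$ lies in $L^2$, it has an image in
$\Gr^2_L=H^2(C,V)$, so that $\delta(z)$ is defined. This applies whenever $z=\Pi z$. If
moreover $z$ is the restriction of a homologically trivial cycle $\bar z=\Pi\bar z$ on
$\overline C\times E^4$, then $\delta(z)$ is the image of $c(\bar z)$. Indeed, both are
obtained from the cycle class by the Hochschild--Serre spectral sequence.

\begin{proposition}
\label{products}
Let $\alpha\in CH^i(C\times P^a)$ and $\beta\in CH^j(C\times P^a\times E^4)$ be
homologically trivial on the geometric fibers over $C$, and suppose that the relative
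composite $\beta_*\alpha$ has codimension $3$. Then its class lies in $L^2$, and
$\delta(\beta_*\alpha)$ comes from $H^1_{\Gal}(N_0\otimes V_0)$, where $N_0$ is the largest
submodule of $H^1(\overline C)$ belonging to $\mathcal T$.
\end{proposition}

\begin{proof}
The classes of $\alpha$ and $\beta$ lie in $L^1$. Their images in $\Gr^1_L$ are elements
$\alpha_1\in H^1(C,W_1)$ and $\beta_1\in H^1(C,W_2)$, where
$$
W_1=H^{2i-1}(P^a)(i),\qquad W_2=H^{2j-1}(P^a\times E^4)(j)
$$
are objects of $\mathcal T$ of weight $-1$. The Leray filtration is compatible with
products and with pushforward along $P^a$. So $\beta_*\alpha$ lies in $L^2$, with image
$\pm\mu(\alpha_1\cup\beta_1)$ in $H^2(C,V_0)$ for a map $\mu:W_1\otimes W_2\to V_0$.

Write $W_l=W_l'\oplus W_l''$, where $W_l'$ is the sum of the simple submodules whose Hodge
degrees lie in $\{-1,0\}$. The Hodge degrees of $W_1'\otimes W_2'$ lie in $[-2,0]$, so $\mu$
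vanishes on it. By symmetry it suffices to treat a product $\alpha_1\cup\beta_1$ with
$\beta_1\in H^1(C,W_2'')$.

For $W$ of weight $-1$ in $\mathcal T$ there is an exact sequence
$$
0\to H^1(k',W)\to H^1(C,W)\to\Hom_{\Gal}(W^\vee,H^1(C)).
$$
The quotient $H^1(C)/H^1(\overline C)$ is a sum of copies of $\Q_p(-1)$. By weights, a map
$W^\vee\to H^1(C)$ has image in $H^1(\overline C)$, hence in $N_0$. For $W=W_2''$ the map is
zero, because $H^1(\overline C)$ has only the Hodge degrees $0$ and $1$. Thus $\beta_1$ comes
from $H^1(k',W_2'')$. By multiplicativity of the spectral sequence,
$$
\delta\mu(\alpha_1\cup\beta_1)=\pm(1\otimes\mu)(\bar\alpha_1\cup\beta_1),
$$
where $\bar\alpha_1\in N_0\otimes W_1$ is the geometric class of $\alpha_1$.
\end{proof}

\begin{lemma}
\label{finite}
Up to isogeny there are only finitely many elliptic curves $X$ over $\bar k$ such that
$H^1(X)$ has a constituent in $\mathcal T$.
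\end{lemma}

\begin{proof}
The determinant $\Q_p(-1)$ of $H^1(X)$ lies in $\mathcal T$. So if one constituent lies in
$\mathcal T$, all of $H^1(X)$ does. If this holds for $m$ pairwise non-isogenous curves, the
connected $p$-adic monodromy group of $P\times E$ surjects onto that of their product.
The latter group has dimension greater than $m$. Indeed, the Hodge group of the product
is the product of the Hodge groups \cite{Im}, and the Mumford--Tate conjecture holds for
products of elliptic curves (\cite{Se}, \cite{Co}). Hence $m$ is bounded.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Choose a finitely generated field of definition $k\subset F$ for $E$ and $P$, and an
element $t\in F$ transcendental over $k$. Take $p$, $X_n$ and $z_n$ from Theorem
\ref{cycles}. By Lemma \ref{finite} we may discard finitely many of them and assume that
no $H^1(X_n)$ has a constituent in $\mathcal T$. Embed each function field $\bar k(X_n)$ in
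$\overline{k(t)}\subset F$, and let $\xi_n\in\Pi CH^3(E^4_F)$ be the generic fiber of $z_n$.
We show that the $\xi_n$ are linearly independent modulo $D_P$.

Suppose that
\begin{equation}
\label{relation}
\sum_{n=1}^ma_n\xi_n=\sum_l\beta_{l*}\alpha_l
\end{equation}
with $a_n\in\Q$ and homologically trivial $\alpha_l,\beta_l$. This relation spreads out over
a smooth connected variety over $\overline{k(t)}$. Restricting to a closed point, we may
assume that it holds over $\overline{k(t)}$. Spreading out again, we obtain a curve $C$ as
above and nonconstant maps $\varphi_n:\overline C\to X_n$ such that (\ref{relation}) holds on
$C\times E^4$, with $\varphi_n^*z_n$ in place of $\xi_n$.

Fix $n$. Let $N\subset H^1(\overline C)$ be the sum of the simple submodules which do not
occur in $H^1(X_n)$. It contains $N_0$, and it contains $\varphi_{n'}^*H^1(X_{n'})$ for
$n'\neq n$. Applying $\delta$ to (\ref{relation}) and using Proposition \ref{products}, we
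find that $a_nc(z_n)$ is killed by the composite
$$
H^1_{\Gal}(H^1(X_n)\otimes V_0)\to
H^1_{\Gal}\bigl((H^1(\overline C)/N)\otimes V_0\bigr)\to
H^1_{\Gal}\bigl((H^1(C)/N)\otimes V_0\bigr).
$$
The first map is injective, since $H^1(X_n)$ is a direct summand of the semisimple module
$H^1(\overline C)/N$. The kernel of the second is a quotient of a sum of copies of
$\Hom_{\Gal}(\Q_p(1),V_0)$, which is zero by Definition \ref{V0}. As $c(z_n)\neq0$, we
conclude that $a_n=0$. \qed

\begin{remark}
The theorem does not conflict with the existence of a category of all mixed motives. The
generic fiber of $Z_0$ is a composite of two correspondences through the curve
$E_{\sigma}$. The $j$-invariant of this curve is transcendental over $k$, so its motive
lies outside the category generated by $E$ and $P$.
\end{remark}

\end{document}
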